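# Inverse scattering transform and global solutions for the $N$-component Gerdjikov–Ivanov equation with arbitrary nonzero boundary conditions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct an inverse scattering transform for the $N$-component Gerdjikov–Ivanov equation that applies to every initial datum with five bounded derivatives. The boundary vectors may be nonparallel, may have different lengths, or may fail to exist. Nothing is assumed about eigenvalues or spectral singularities. The scattering datum is one vector-valued Weyl function, whose analyticity, symmetries and asymptotic behavior follow from a Riccati equation. The inverse problem is a matrix Riemann–Hilbert problem without poles, and we prove that it is uniquely solvable for all $(x,t)$. Its solution yields the unique global bounded classical solution of the Cauchy problem. A pointwise stability estimate shows that the flow preserves the boundary conditions. Global existence and uniqueness for the scalar derivative nonlinear Schrödinger equation with large nondecaying data follow as a corollary.

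## 1. Introduction

The inverse scattering transform (IST) replaces an integrable nonlinear evolution by a linear evolution of spectral data. It solves a Cauchy problem once two further facts are known: the inverse problem has a solution, and the reconstructed potential takes the prescribed initial and boundary values. Under nonzero boundary conditions (NZBCs), these facts are often assumed.

The Gerdjikov–Ivanov (GI) equation [1] is an integrable derivative nonlinear Schrödinger (DNLS) equation, gauge equivalent to the Kaup–Newell equation [2]. We study its $N$-component form [3],

$$
iu_t+u_{xx}-i(u_x^\dagger u)u+\tfrac12|u|^4u=0,\qquad u(x,0)=u^{\rm in}(x)\in\mathbb C^N,\qquad N\ge1. \tag{1.1}
$$

Here $*$, $T$ and $\dagger$ denote conjugation, transposition and conjugate transposition. For $u_0>0$, the usual NZBCs are

$$
\lim_{x\to\pm\infty}u(x,t)\,e^{\frac32iu_0^4t-iu_0^2x}=u_\pm,\qquad |u_\pm|=u_0. \tag{1.2}
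$$

The IST with NZBCs was developed for $N=1$ in [4] and for $N=2$ in [5]. Zhang, Zhu and Zhang [6] recently treated all $N$. They assume that $u_+$ and $u_-$ are parallel, that the discrete eigenvalues are simple and finite in number, and that there are no spectral singularities. They also presuppose a solution satisfying (1.2), and they do not prove that their Riemann–Hilbert (RH) problem is solvable. They list nonparallel boundary vectors and higher-order poles as open directions. For the defocusing Manakov system, nonparallel NZBCs were studied in [7].

For the scalar DNLS equation, large-data global well-posedness is known for decaying data [8–10] and, recently, on the circle [11]. For nonvanishing boundary conditions, Molinet and Tanaka [12] proved local well-posedness. For other equations there is a theory without any decay. Kotani [13] constructed the KdV flow from Weyl functions on a contour approaching the spectrum, and S. Zhang [14] proved the required Weyl asymptotics for potentials with bounded derivatives. Kotani, Wang, Xu and Zhang [15] obtained global cubic NLS flows for data in $W^{5,\infty}$; see also Klaus [16]. To our knowledge, no such result was available for an equation of DNLS type, even when $N=1$.

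In this paper we remove all the boundary and spectral hypotheses of [6]. For every $N$ and every $u^{\rm in}\in W^{5,\infty}(\mathbb R;\mathbb C^N)$, we prove the following.

- An $(N+1)\times(N+1)$ RH problem determined by $u^{\rm in}$ is uniquely solvable for all $(x,t)$ (Theorem 1).
- It reconstructs a global bounded classical solution of (1.1), and there is no other (Theorem 2).
- The solution at $x$ depends on the data at $y$ with a weight that decays in $|x-y|$ (Theorem 3). Consequently (1.2) persists for nonparallel $u_\pm$, as do more general boundary conditions (Corollary 1).

Several ideas come from earlier work. The use of Weyl asymptotics near the spectrum, and of compactness to obtain bounds uniform in $x$, is found in [13–15]. Covering spectral singularities by a region where another solution is used goes back to Zhou [17]; we use an entire solution there, as Bilman and Miller do [18]. The vanishing argument is modeled on [19], the nonanalytic extension on [20], and the Phragmén–Lindelöf argument on [21]. The new work is the construction for the $N$-component quadratic spectral problem and the three theorems it yields.

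Section 2 treats the direct problem and the time evolution. Section 3 solves the inverse problem and derives the consequences. Section 4 discusses the scope of the results.

## 2. Direct scattering

### 2.1. Lax pair and spectral regions

We write $|\cdot|$ for the Euclidean or operator norm, $\langle y\rangle=(1+|y|^2)^{1/2}$, and $F^\sharp(k)=F(k^*)^\dagger$. Subscripts $d$ and $o$ denote the block-diagonal and off-diagonal parts of a matrix on $\mathbb C\oplus\mathbb C^N$. Put

$$
q=u^*,\qquad \sigma=\begin{pmatrix}1&0\\0&-I_N\end{pmatrix},\qquad Q=\begin{pmatrix}0&q^\dagger\\-q&0\end{pmatrix},\qquad \zeta=k^2,\qquad \theta=k^2x+2k^4t .
$$

The Lax pair of (1.1) is $\varphi_x=X\varphi$, $\varphi_t=Y\varphi$, where

$$
\begin{aligned}
X&=-ik^2\sigma+kQ-\tfrac i2\sigma Q^2,\\
Y&=-2ik^4\sigma+2k^3Q-ik^2\sigma Q^2+ik\sigma Q_x-\tfrac12[Q,Q_x]+\tfrac i4\sigma Q^4 .
\end{aligned}\tag{2.1}
$$

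Indeed, $Q\sigma=-\sigma Q$ gives

$$
X_t-Y_x+[X,Y]=k\mathcal E-\tfrac i2\sigma(\mathcal EQ+Q\mathcal E),\qquad
\mathcal E=Q_t-i\sigma Q_{xx}+QQ_xQ-\tfrac i2\sigma Q^5, \tag{2.2}
$$

and $\mathcal E=0$ is the differential equation in (1.1).

A *bounded classical solution* on an interval $J\ni0$ is a solution for which $u,u_x,u_{xx},u_t$ are continuous on $\mathbb R\times J$ and bounded on $\mathbb R\times J'$ for each compact $J'\subset J$.

For $L\ge1$, set $\eta(k)=|k|^2\operatorname{Im}k^2$ and

$$
D=\{|\eta|<4L\},\qquad \Gamma=\{|\eta|=4L\},\qquad \Omega=\{|\eta|>4L\}.
$$

The contour $\Gamma$ consists of four disjoint smooth curves, one in each quadrant. The region $D$ contains $\mathbb R\cup i\mathbb R$. On $\overline D$ we have $|\operatorname{Im}k^2|\le2\sqrt L$ and $|\operatorname{Im}k^4|\le8L$. Hence $e^{\pm i\theta\sigma}$ is bounded on $\overline D$, locally uniformly in $(x,t)$.

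The circle $|k|=\rho$ meets $D$ in a set of angular measure $O(\rho^{-4})$. Thus, for $g\ge0$,

$$
\iint_Dg(|k|)\,dA\le C\int_0^\infty g(\rho)\langle\rho\rangle^{-3}d\rho. \tag{2.3}
$$

In particular, $D$ has finite area.

Finally, let $\mathcal R$ be the union of the twelve rays $\arg k=\pi/12+j\pi/6$. It is invariant under conjugation, and $|\operatorname{Im}\zeta|\ge|\zeta|/2$ on it.

### 2.2. The Weyl function

The line spanned by $\binom1a$, with $a(x)\in\mathbb C^N$, is invariant under $\varphi_x=X\varphi$ if and only if

$$
a_x=-kq+2ik^2a-\tfrac i2(qq^\dagger+|q|^2)a-k(q^\dagger a)a. \tag{2.4}
$$

Substitute $a=(q+r)/(2ik)$. This is a vector Riccati form of a standard change of variables for the scalar problem [2, 22]. It gives

$$
r_x=2i\zeta r+\tfrac i2(q^\dagger r)r-f,\qquad f=q_x+\tfrac i2|q|^2q. \tag{2.5}
$$

The formal solution $\sum r_j\zeta^{-j}$ is determined by

$$
2ir_1=f,\qquad 2ir_{j+1}=\partial_xr_j-\tfrac i2\sum_{l=1}^{j-1}(q^\dagger r_l)r_{j-l}.
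$$

Each $r_j$ is a polynomial in $q$, $q^*$ and their derivatives up to order $j$. For $n\ge1$ put

$$
p=\sum_{j=1}^nr_j\zeta^{-j},\qquad a_n=\frac{q+p}{2ik},\qquad E=p_x-2i\zeta p-\tfrac i2(q^\dagger p)p+f.
$$

Then $E$ contains only the powers $\zeta^{-n},\dots,\zeta^{-2n}$. Its coefficients are polynomials in derivatives of order at most $n+1$.

Define $\mathcal U_1=\{k:|\operatorname{Im}\zeta|>L\}$, and $\mathcal U_n=\{k:|\eta|>L\}$ for $n\ge2$. On each of these sets, $|k|^4\ge|\zeta||\operatorname{Im}\zeta|>L$.

**Proposition 1.** *Let $\|q\|_{W^{n+1,\infty}}\le A$, and let $L$ be sufficiently large in terms of $N,n,A$. For $k\in\mathcal U_n$, Eq. (2.5) has a solution $r=p+\delta$ on $\mathbb R$ that is analytic and even in $k$ and satisfies*

$$
|\delta|\le\frac{L}{|\zeta|^n|\operatorname{Im}\zeta|},\qquad A|r|\le\frac L{|\zeta|},\qquad |a|\le\frac12. \tag{2.6}
$$

*Moreover, $|a_n|\le\frac12$ whenever $|k|^4\ge L$.*

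*Proof.* The equation for $\delta$ is $\delta_x=2i\zeta\delta+F(\delta)$, where

$$
F(\delta)=\tfrac i2\big[(q^\dagger p)\delta+(q^\dagger\delta)p+(q^\dagger\delta)\delta\big]-E.
$$

We solve

$$
\delta(x)=\int_{\mp\infty}^xe^{2i\zeta(x-y)}F(\delta)(y)\,dy,\qquad \pm\operatorname{Im}\zeta>0, \tag{2.7}
$$

in the ball $\|\delta\|_\infty\le|\zeta|^{-1}$ of bounded continuous functions. For $|\zeta|\ge1$ we have $|p|\le C|\zeta|^{-1}$ and $|E|\le C|\zeta|^{-n}$. So on this ball

$$
|F(\delta)|\le C_1\big(|\zeta|^{-1}|\delta|+|\zeta|^{-n}\big),\qquad |F(\delta)-F(\delta')|\le C_1|\zeta|^{-1}|\delta-\delta'|, \tag{2.8}
$$

where $C$ and $C_1$ depend only on $N,n,A$.

The convolution in (2.7) has norm $1/(2|\operatorname{Im}\zeta|)$. If $L\ge C_1$ and $k\in\mathcal U_n$, the right side of (2.7) therefore preserves the ball and is a contraction with ratio at most $\frac12$. Its fixed point satisfies

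$$
\|\delta\|_\infty\le\tfrac12\|\delta\|_\infty+\frac{C_1}{2|\zeta|^n|\operatorname{Im}\zeta|},
$$

which gives the first bound. The iterates are analytic in $\zeta$ and converge uniformly, so $\delta$ is analytic. Finally, $|r|\le(C+1)/|\zeta|$, and the remaining bounds follow for large $L$. ∎

We call $a(x,k)$ the *Weyl function*.

### 2.3. Symmetries and Weyl eigenfunctions

Define

$$
P(x,k)=\begin{pmatrix}0&-a^\sharp\\a&0\end{pmatrix}.
$$

Then $|P|\le\frac12$ and $P=O(k^{-1})$. The two symmetries are

$$
P^\sharp=-P,\qquad \sigma P(x,-k)\sigma=P(x,k). \tag{2.9}
$$

**Proposition 2.** *Under the hypotheses of Proposition 1, the solutions of $\psi_x=X\psi$ are the functions $\psi=(I+P)b$ with*

$$
b_x=\Lambda b,\qquad \Lambda=-i\zeta\sigma+\operatorname{diag}\big(-\tfrac i2q^\dagger r,\ \tfrac i2q\,r^\sharp\big). \tag{2.10}
$$

*Write $b=\binom{b_1}{b'}$ and let $\pm\operatorname{Im}\zeta>0$. Then $\psi$ is bounded on $\mathbb R_\mp$ exactly when $b'=0$, and bounded on $\mathbb R_\pm$ exactly when $b_1=0$.*

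*Proof.* Let $Z=P_x-X_o-[X_d,P]+PX_oP$. This matrix is off-diagonal, and its lower block vanishes by (2.4). Since $X^\sharp=-X$ and $P^\sharp=-P$, we have $Z^\sharp=-Z$. Hence $Z=0$, which means

$$
P_x=X(I+P)-(I+P)(X_d+X_oP).
$$

Substituting $a=(q+r)/(2ik)$ gives $X_d+X_oP=\Lambda$. This proves (2.10).

By (2.6), $|\Lambda+i\zeta\sigma|\le\frac12|\operatorname{Im}\zeta|$. For $\operatorname{Im}\zeta>0$, a nonzero $|b_1|$ therefore increases in $x$, and a nonzero $|b'|$ decreases, at exponential rate at least $\frac12\operatorname{Im}\zeta$. The roles are reversed for $\operatorname{Im}\zeta<0$. The claim follows because $I+P$ and its inverse are bounded. ∎

Thus $\binom1a$ spans the unique line of solutions bounded on $\mathbb R_\mp$. In particular, $a$ does not depend on $n$, $A$ or $L$, and it commutes with translations of the potential. The scattering datum of $u^{\rm in}$ is

$$
a(k):=a(0,k),\qquad P(k):=P(0,k).
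$$

**Remark.** Under the NZBCs of [6], $a(k)$ is the quotient of the last $N$ entries by the first entry of a Jost column at the origin. In the notation of that paper, with $z\sim2k$, the column is $\varphi_{-1}$ when $\operatorname{Im}k^2>0$ and $\varphi_{+1}$ when $\operatorname{Im}k^2<0$. Each column refers to only one end of the line, so the angle between $u_+$ and $u_-$ plays no role.

Proposition 2 also shows that no nonzero solution is bounded on $\mathbb R$ when $k\in\Omega\cup\Gamma$. All eigenvalues, of whatever number and multiplicity, therefore lie in $D$. So do the branch points and spectral singularities, which belong to $\mathbb R\cup i\mathbb R$.

### 2.4. Asymptotic behavior and time evolution

Fix $u^{\rm in}$ and $(x,t)$. Call an entire invertible matrix function $\varphi(k)$ *normalized at $(x,t)$* if $|\varphi|+|\varphi^{-1}|\le Ce^{C|k|^4}$ and

$$
\varphi(k)\,(I+P(k))\,e^{i\theta\sigma}\to I\qquad\text{as }k\to\infty\text{ along }\mathcal R .
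$$

**Proposition 3.** *At most one function is normalized at $(x,t)$.*

*Proof.* If $\varphi_1$ and $\varphi_2$ are normalized, then $\varphi_1\varphi_2^{-1}$ is entire of order at most $4$ and tends to $I$ along $\mathcal R$. The sectors between the rays have opening $\pi/6<\pi/4$. By the Phragmén–Lindelöf theorem, $\varphi_1\varphi_2^{-1}$ is bounded. Liouville's theorem gives $\varphi_1=\varphi_2$. ∎

**Proposition 4.** *(a) Let $u^{\rm in}\in W^{2,\infty}$, and let $\hat\varphi_x=X\hat\varphi$ with $\hat\varphi(0,k)=I$. Then*

$$
\hat\varphi(x,k)(I+P(k))=(I+P(x,k))B(x,k), \tag{2.11}
$$

*where $B$ is block diagonal and $Be^{ik^2x\sigma}\to I$ along $\mathcal R$. In particular, $\hat\varphi(x,\cdot)$ is normalized at $(x,0)$.*

*(b) Let $u$ be a bounded classical solution of (1.1) on $J$, and let $\hat\varphi$ solve its Lax pair with $\hat\varphi(0,0,k)=I$. Then $\hat\varphi(x,t,\cdot)$ is normalized at $(x,t)$ for every $(x,t)\in\mathbb R\times J$.*

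*Proof.* In (b), $\hat\varphi$ exists by (2.2). In both parts it is entire in $k$, and Gronwall's inequality gives the growth bounds.

(a) By Proposition 2, $B_x=\Lambda B$ and $B(0)=I$. The matrix $\Lambda$ is block diagonal and equals $-ik^2\sigma+O(k^{-2})$. Hence $B$ is block diagonal and $Be^{ik^2x\sigma}=I+O(k^{-2})$.

(b) We may take $J$ compact. Proposition 1 with $n=1$ applies to $u(\cdot,t)$ uniformly in $t$, and it defines $P(x,t,k)$ for large $k\in\mathcal R$. Put

$$
\Psi=\hat\varphi\,(I+P(k)),\qquad B=(I+P(x,t,k))^{-1}\Psi .
$$

For fixed $k$, the matrix $Y$ is bounded on $\mathbb R\times J$. A column of $\Psi$ that is bounded on a half-line at time $0$ is therefore bounded there at every time. By Proposition 2, $B$ remains block diagonal. Thus $B=\Psi_d$ and $PB=\Psi_o$, and the diagonal part of $\Psi_t=Y\Psi$ reads

$$
B_t=(Y_d+Y_oP)B .
$$

On $\mathcal R$, (2.6) gives $\delta=O(k^{-4})$. Using $Q^3=-|q|^2Q$, we obtain

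$$
P=\frac{P_1}k+\frac{P_3}{k^3}+O(k^{-5}),\qquad P_1=-\tfrac i2\sigma Q,\qquad P_3=\tfrac14Q_x+\tfrac i8\sigma Q^3 .
$$

Now $Y_o=2k^3Q+ik\sigma Q_x$, and

$$
2QP_1=i\sigma Q^2,\qquad 2QP_3+i\sigma Q_xP_1=\tfrac12[Q,Q_x]-\tfrac i4\sigma Q^4 .
$$

These expressions cancel the terms of order $k^2$ and $k^0$ in $Y_d$. Hence $Y_d+Y_oP=-2ik^4\sigma+O(k^{-2})$. Together with (a), this gives $Be^{i\theta\sigma}=I+O(k^{-2})$, and so $\Psi e^{i\theta\sigma}\to I$. ∎

## 3. Inverse problem

Fix an integer $m\ge5$ and $A>0$, and let

$$
\mathfrak B=\{u^{\rm in}:\ \|u^{\rm in}\|_{W^{m,\infty}}\le A\}.
$$

Take $n=m-1$ and fix $L$ as in the proof of Proposition 1. Then $|\delta|\le|k|^{4-2m}$ on $\{|\eta|>L\}$. Constants below depend on $N,m,A,L$ and, where relevant, on a compact set of $(x,t)$. They do not depend on $u^{\rm in}\in\mathfrak B$.

### 3.1. Riemann–Hilbert problem

**RH problem.** Given $(x,t)\in\mathbb R^2$, find an $(N+1)\times(N+1)$ matrix $M(x,t,k)$ with the following properties.

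1. $M$ is analytic in $D$ and in $\Omega$, with continuous boundary values $M_D$ and $M_\Omega$ on $\Gamma$.
2. On $\Gamma$,
$$
M_\Omega=M_D\begin{pmatrix}1&-a^\sharp(k)e^{-2i\theta}\\a(k)e^{2i\theta}&I_N\end{pmatrix}. \tag{3.1}
$$
3. $M\to I$ uniformly as $k\to\infty$ in $\mathbb C\setminus\Gamma$.

The jump matrix is $e^{-i\theta\sigma}(I+P)e^{i\theta\sigma}$. There are no residue conditions.

To solve this problem, we extend $P$ smoothly into $D$. Choose an even smooth function $\chi:\mathbb R\to[0,1]$ with $\chi(s)=0$ for $|s|\le2L$ and $\chi(s)=1$ for $|s|\ge3L$. Put

$$
\chi_1=\chi(\eta),\qquad \chi_2=\chi(|k|^4),\qquad \chi_3=1-(1-\chi_1)(1-\chi_2).
$$

Evaluating $a$, $a_n$ and $\delta$ at $x=0$, define

$$
\tilde a=\chi_1a+(1-\chi_1)\chi_2a_n=\chi_1\frac{\delta}{2ik}+\chi_3a_n,\qquad
\tilde P=\begin{pmatrix}0&-\tilde a^\sharp\\ \tilde a&0\end{pmatrix},\qquad G=I+\tilde P. \tag{3.2}
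$$

Then $G=I+P$ on $\overline\Omega$. With $\bar\partial=\partial/\partial k^*$,

$$
\bar\partial\tilde a=(\bar\partial\chi_1)\frac\delta{2ik}+(\bar\partial\chi_3)a_n. \tag{3.3}
$$

Both terms are supported in $\{|\eta|\le3L\}$, and the second has compact support. Also $|\bar\partial\chi_1|\le C|k|^3$. Therefore

$$
\tilde P=\tilde P_o=-\tilde P^\sharp,\qquad |\tilde P|\le\min\{\tfrac12,\,C\langle k\rangle^{-1}\},\qquad |\bar\partial G|\le C\langle k\rangle^{6-2m}\mathbf 1_D. \tag{3.4}
$$

Let $\mathcal G$ be the closure in $C^1_{\rm loc}(\mathbb C)$ of the set of matrices $G$ arising from $\mathfrak B$. The functions $\delta$ are analytic and uniformly bounded on $\{|\eta|>L\}$, and the coefficients of $a_n$ are uniformly bounded. By Montel's theorem, $\mathcal G$ is compact. Every element of $\mathcal G$ satisfies (3.4).

For $G\in\mathcal G$ define

$$
w=e^{-i\theta\sigma}G^{-1}(\bar\partial G)e^{i\theta\sigma}.
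$$

Since the exponentials are bounded on $D$,

$$
|\partial_x^j\partial_t^lw|\le C\langle k\rangle^{6-2m+2j+4l}\mathbf 1_D. \tag{3.5}
$$

### 3.2. Solvability

For $g\in L^3(D)$, extended by zero, let

$$
\mathcal Cg(k)=\frac1\pi\iint_D\frac{g(s)}{k-s}\,dA(s).
$$

**Proposition 5.** *The operator $\mathcal C$ is compact from $L^3(D)$ to the space $C_0(\mathbb C)$ of continuous functions vanishing at infinity, and $\bar\partial\mathcal Cg=g$. If $\nu\ge1$ is an integer and $k^\nu g\in L^3(D)$, then uniformly as $k\to\infty$,*

$$
\mathcal Cg(k)=\sum_{j=1}^\nu\frac1{\pi k^j}\iint_Ds^{j-1}g\,dA+o(k^{-\nu}). \tag{3.6}
$$

*Proof.* For $g$ supported in a fixed bounded set, it is classical that $\bar\partial\mathcal Cg=g$ and that the $C^{1/3}$ norm of $\mathcal Cg$ is at most $C\|g\|_3$ [23, Ch. I]. Also $|\mathcal Cg|\le C\|g\|_3\langle k\rangle^{-1}$. The Arzelà–Ascoli theorem gives compactness in this case.

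For any set $D'$ of finite area,

$$
\iint_{D'}|k-s|^{-3/2}dA(s)\le C\operatorname{area}(D')^{1/4}.
$$

By Hölder's inequality and (2.3), $\mathcal C$ is thus the norm limit of its restrictions to bounded subsets of $D$. This proves the first statement. For (3.6), use

$$
\frac1{k-s}=\sum_{j=1}^\nu\frac{s^{j-1}}{k^j}+\frac{s^\nu}{k^\nu(k-s)}. \qquad ∎
$$

Let $Kg=\mathcal C(gw)$, acting on bounded continuous matrix functions on $\mathbb C$.

**Proposition 6.** *For every $G\in\mathcal G$ and $(x,t)\in\mathbb R^2$, the operator $1-K$ is invertible. Its inverse is bounded uniformly for $G\in\mathcal G$ and $(x,t)$ in compact sets.*

*Proof.* By (3.5) and Proposition 5, $K$ is compact. It suffices to prove that $1-K$ is injective.

Suppose $g=Kg$. Then $g\in C_0(\mathbb C)$ and $\bar\partial g=gw$. The continuous function $\psi=ge^{-i\theta\sigma}G^{-1}$ satisfies $\bar\partial\psi=0$ in distributions, so it is entire.

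The matrix $G^\sharp G=I-\tilde P^2$ is block diagonal and hence commutes with $e^{i\theta\sigma}$. Therefore

$$
\psi\psi^\sharp=g\,(I-\tilde P^2)^{-1}g^\sharp. \tag{3.7}
$$

The left side is entire, and the right side tends to zero. Thus $\psi\psi^\sharp\equiv0$. For real $k$ this says $\psi\psi^\dagger=0$. So $\psi$ vanishes on $\mathbb R$, hence everywhere, and $g=0$.

By (3.5) and dominated convergence, $(G,x,t)\mapsto w\in L^3(D)$ is continuous. Hence $(1-K)^{-1}$ is norm continuous in $(G,x,t)$, and it is bounded on compact sets. ∎

**Theorem 1.** *For every $u^{\rm in}\in\mathfrak B$ and every $(x,t)\in\mathbb R^2$, the RH problem has exactly one solution.*

*Proof.* Set

$$
\mu=(1-K)^{-1}I,\qquad \varphi=\mu e^{-i\theta\sigma}G^{-1}. \tag{3.8}
$$

Then $\mu\to I$ at infinity and $\bar\partial\mu=\mu w$. As in the preceding proof, $\varphi$ is entire. The computation (3.7) now gives $\varphi\varphi^\sharp\to I$, so

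$$
\varphi\varphi^\sharp=I. \tag{3.9}
$$

Define $M=\varphi e^{i\theta\sigma}$ in $D$ and $M=\varphi(I+P)e^{i\theta\sigma}$ in $\Omega$. Conditions 1 and 2 hold by construction. In $\Omega$ we have $M=\mu$. In $D$ we have $M=\mu e^{-i\theta\sigma}G^{-1}e^{i\theta\sigma}$, where $G\to I$ and the exponentials are bounded. This proves condition 3.

The matrix $M$ is invertible by (3.9). If $M'$ is another solution, then $M'M^{-1}$ is continuous across $\Gamma$. It is therefore entire, and it tends to $I$. Hence $M'=M$. ∎

We record three consequences of this construction.

- By (3.8) and (3.9), $\varphi$ is normalized at $(x,t)$.
- The entire function $\det(\varphi e^{i\theta\sigma})=\det\mu/\det G$ tends to $1$, so $\det\mu=\det G$. Hence $\mu^{-1}$, like $\mu$, is bounded uniformly for $u^{\rm in}\in\mathfrak B$ and $(x,t)$ in compact sets.
- By (2.9) and uniqueness, $\sigma M(-k)\sigma=M(k)$.

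### 3.3. Reconstruction of the potential

Let $M_{21}$ denote the lower left $N\times1$ block of $M$.

**Theorem 2.** *Let $N\ge1$, $m\ge5$ and $u^{\rm in}\in\mathfrak B$. The formula*

$$
u^*(x,t)=2i\lim_{\Omega\ni k\to\infty}k\,M_{21}(x,t,k) \tag{3.10}
$$

*defines a bounded classical solution of (1.1) for all $t\in\mathbb R$. For $j+2l\le m-3$, the derivative $\partial_x^j\partial_t^lu$ is continuous and*

$$
\sup_{x\in\mathbb R,\ |t|\le T}|\partial_x^j\partial_t^lu|\le C(N,m,A,T). \tag{3.11}
$$

*Every bounded classical solution of (1.1) on an interval $J\ni0$ coincides with $u$ on $\mathbb R\times J$.*

*Proof. Step 1: regularity and expansions.* Let $j+2l\le m-3$. By (3.5), the map $(x,t)\mapsto w\in L^3(D)$ has a continuous derivative $\partial_x^j\partial_t^lw$. Differentiating $(1-K)\mu=I$ and using Proposition 6, we see that $\mu$ has the same continuous derivatives in the supremum norm. They are bounded uniformly for $u^{\rm in}\in\mathfrak B$ and $(x,t)$ in compact sets. The same holds for

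$$
\mu_1=\frac1\pi\iint_D\mu w\,dA .
$$

Since $m\ge5$, the functions $k^4\mu w$, $k^2(\mu w)_x$ and $(\mu w)_t$ are bounded. Proposition 5 gives

$$
\mu=I+\sum_{j=1}^4\frac{\mu_j}{k^j}+o(k^{-4}),\qquad \mu_x=\frac{\partial_x\mu_1}k+O(k^{-2}),\qquad \mu_t=o(1). \tag{3.12}
$$

By the symmetry of $M$, the coefficient $\mu_j$ is off-diagonal for odd $j$ and block diagonal for even $j$.

*Step 2: the Lax pair.* Write

$$
S=\mu\sigma\mu^{-1}=\sigma+\sum_{j=1}^4S_jk^{-j}+o(k^{-4}).
$$

The $S_j$ have the same block pattern as the $\mu_j$. From (3.8),

$$
\varphi_x\varphi^{-1}=\mu_x\mu^{-1}-ik^2S,\qquad \varphi_t\varphi^{-1}=\mu_t\mu^{-1}-2ik^4S. \tag{3.13}
$$

The left sides are entire. By (3.12) and Liouville's theorem,

$$
\begin{aligned}
\varphi_x\varphi^{-1}&=-i(k^2\sigma+kS_1+S_2),\\
\varphi_t\varphi^{-1}&=-2i(k^4\sigma+k^3S_1+k^2S_2+kS_3+S_4).
\end{aligned}\tag{3.14}
$$

Define $Q=-iS_1=2i\sigma\mu_1$. By (3.9), $(\varphi_x\varphi^{-1})^\sharp=-\varphi_x\varphi^{-1}$, so $Q^\dagger=-Q$. Hence $Q$ has the form given in Section 2.1, with $q=2i(\mu_1)_{21}$. This is (3.10).

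The coefficient of $k^{-1}$ in the first equation of (3.13) gives $iS_3=\partial_x\mu_1$. The coefficients of $k^{-2}$ and $k^{-4}$ in $S^2=I$ give

$$
2\sigma S_2+S_1^2=0,\qquad 2\sigma S_4+S_1S_3+S_3S_1+S_2^2=0.
$$

Consequently

$$
S_2=\tfrac12\sigma Q^2,\qquad S_3=-\tfrac12\sigma Q_x,\qquad S_4=-\tfrac i4[Q,Q_x]-\tfrac18\sigma Q^4 .
$$

Thus (3.14) is exactly the Lax pair (2.1). By Step 1, $X_t$ and $Y_x$ are continuous, so $\varphi_{xt}=\varphi_{tx}$. Equation (2.2) then gives $\mathcal E=0$.

*Step 3: initial value and uniqueness.* By Propositions 3 and 4(a), $\varphi(x,0,k)$ equals the fundamental solution $\hat\varphi(x,k)$ built from $u^{\rm in}$. Comparing $\varphi_x\varphi^{-1}$ with $\hat\varphi_x\hat\varphi^{-1}$ gives $u(\cdot,0)=u^{\rm in}$.

Let $v$ be any bounded classical solution of (1.1) on $J$. By Propositions 3 and 4(b), its fundamental solution equals $\varphi$. The same comparison gives $v=u$.

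*Step 4: bounds uniform in $x$.* Fix $y\in\mathbb R$. The translate $u^{\rm in}(\cdot+y)$ belongs to $\mathfrak B$, and its scattering matrix function is $P(y,k)$. Put

$$
\varphi^{y}(x,t,k)=\varphi(x+y,t,k)\,\varphi(y,0,k)^{-1}.
$$

By (2.11), for large $k\in\mathcal R$,

$$
\varphi^y(x,t,k)\,(I+P(y,k))\,e^{i\theta\sigma}=\mu(x+y,t,k)\big(B(y,k)e^{ik^2y\sigma}\big)^{-1}\to I .
$$

So $\varphi^y$ is the normalized function of the translated datum. The solution reconstructed from that datum is therefore $u(x+y,t)$. Applying the bounds of Step 1 to it at $x=0$ proves (3.11). Since $m-3\ge2$, $u$ is a bounded classical solution. ∎

By uniqueness, $u$ does not depend on the choices of $m$, $A$, $L$ or $\chi$.

### 3.4. Dependence on the initial data

**Theorem 3.** *Let $u$ and $v$ be the solutions with data $u^{\rm in},v^{\rm in}\in\mathfrak B$, and put*

$$
h=\sum_{j=0}^m\big|\partial_x^j(u^{\rm in}-v^{\rm in})\big|.
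$$

*Then for all $x\in\mathbb R$ and $|t|\le T$,*

$$
|u(x,t)-v(x,t)|\le C(N,m,A,T)\int_{\mathbb R}\frac{h(y)}{\langle x-y\rangle^{m-1}}\,dy. \tag{3.15}
$$

*Proof.* By translation we may take $x=0$. A prime marks quantities built from $v^{\rm in}$, and $\Delta$ denotes the difference between unprimed and primed quantities.

Let $|\eta|>L$ and $\beta=|\operatorname{Im}\zeta|$. Recall that $n=m-1$, $|\delta'|\le|\zeta|^{1-n}$ and $C_1/|\zeta|\le\beta$. We also have $|\Delta q|\le h$, $|\Delta p|\le Ch|\zeta|^{-1}$ and $|\Delta E|\le Ch|\zeta|^{-n}$. With (2.8), these give

$$
|F(\delta)-F'(\delta')|\le\beta|\Delta\delta|+C|\zeta|^{-n}h .
$$

For $\operatorname{Im}\zeta>0$, Eq. (2.7) yields

$$
|\Delta\delta(x)|\le\int_{-\infty}^xe^{-2\beta(x-y)}\big(\beta|\Delta\delta|+C|\zeta|^{-n}h\big)(y)\,dy .
$$

The kernel $\beta e^{-2\beta s}$ has integral $\frac12$ on $\mathbb R_+$, so we may iterate. Summing the iterates replaces $e^{-2\beta s}$ by $e^{-\beta s}$. The case $\operatorname{Im}\zeta<0$ is symmetric. Since $\beta\ge|k|^{-2}$, we obtain

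$$
|\Delta\delta(0)|\le C|k|^{2-2m}H(k),\qquad H(k)=\int_{\mathbb R}e^{-|y|/\langle k\rangle^2}h(y)\,dy .
$$

The coefficients of $a_n$ involve derivatives at $0$ of order at most $m-1$. Their differences are therefore bounded by $CH_0$, where $H_0=\int_{-1}^1h$. From (3.2)–(3.4),

$$
|\Delta G|\le C\big(H_0+\langle k\rangle^{1-2m}H\big),\qquad
|\Delta\bar\partial G|+|\Delta w|\le C\big(H_0+\langle k\rangle^{4-2m}H\big)\mathbf 1_D .
$$

Now

$$
\int_0^\infty\langle\rho\rangle^{1-2m}e^{-|y|/\langle\rho\rangle^2}d\rho\le C\langle y\rangle^{1-m},
$$

as one sees by substituting $s=\rho^{-2}$ on $\rho\ge1$. Together with (2.3), this gives

$$
\|\Delta w\|_{L^1(D)}\le C\int_{\mathbb R}\langle y\rangle^{1-m}h(y)\,dy. \tag{3.16}
$$

Finally, $\mu\mu'^{-1}\to I$ at infinity and $\bar\partial(\mu\mu'^{-1})=\mu(\Delta w)\mu'^{-1}$. Liouville's theorem gives

$$
\mu\mu'^{-1}=I+\mathcal C\big(\mu(\Delta w)\mu'^{-1}\big).
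$$

Comparing coefficients of $k^{-1}$ by (3.6), we find

$$
\Delta\mu_1=\frac1\pi\iint_D\mu(\Delta w)\mu'^{-1}dA .
$$

Since $\mu$ and $\mu'^{-1}$ are uniformly bounded, (3.16) proves (3.15). ∎

Let $C_b^\infty$ be the Fréchet space of smooth functions all of whose derivatives are bounded. By (3.11), the flow preserves $C_b^\infty$. By (3.15) and interpolation, it depends continuously on the data in this space. Thus (1.1) is globally well posed in $C_b^\infty(\mathbb R;\mathbb C^N)$.

### 3.5. Nonzero boundary conditions

For any $c_\pm\in\mathbb C^N$ and $\kappa_\pm\in\mathbb R$, the differential equation in (1.1) has the plane-wave solutions

$$
v_\pm=c_\pm e^{i(\kappa_\pm x-\omega_\pm t)},\qquad \omega_\pm=\kappa_\pm^2+\kappa_\pm|c_\pm|^2-\tfrac12|c_\pm|^4 .
$$

Condition (1.2) is the case $c_\pm=u_\pm$, $\kappa_\pm=u_0^2$. Let $L^{1,1}$ denote $L^1$ with weight $\langle x\rangle$.

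**Corollary 1.** *Let $c_\pm$ and $\kappa_\pm$ be arbitrary, let $u^{\rm in}\in W^{5,\infty}$, and set*

$$
h_\pm=\sum_{j=0}^5\big|\partial_x^j\big(u^{\rm in}-v_\pm(\cdot,0)\big)\big|.
$$

*The solution (3.10) has the following properties, locally uniformly in $t\in\mathbb R$.*

1. *If $h_\pm\to0$ as $x\to\pm\infty$, then $u-v_\pm\to0$ as $x\to\pm\infty$.*
2. *If $h_\pm\in L^{1,1}(\mathbb R_\pm)$, then $(u-v_\pm)(\cdot,t)\in L^{1,1}(\mathbb R_\pm)$.*
3. *If $u^{\rm in}$ is smooth and all derivatives of $u^{\rm in}-v_\pm(\cdot,0)$ decay faster than every power at $\pm\infty$, then the same is true of $(u-v_\pm)(\cdot,t)$.*

*In particular, the Cauchy problem (1.1)–(1.2) has a unique global bounded classical solution for data as in item 1, whether or not $u_+$ and $u_-$ are parallel.*

*Proof.* By Theorem 2, $v_+$ is the solution with datum $v_+(\cdot,0)$. Theorem 3 with $m=5$ gives

$$
|u-v_+|\le C\,\langle\cdot\rangle^{-4}*h_+,
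$$

and $h_+$ is bounded. Item 1 follows by dominated convergence.

For item 2, split the convolution at $y=0$. The part $y<0$ is $O(\langle x\rangle^{-3})$ for $x>0$, so it lies in $L^{1,1}(\mathbb R_+)$. For the part $y>0$, use $\langle x\rangle\le2\langle x-y\rangle\langle y\rangle$ and Fubini's theorem.

In item 3, Theorem 3 applies for every $m$ and gives $u-v_+=O(x^{2-m})$ as $x\to+\infty$. All derivatives of $u-v_+$ are bounded by (3.11). Interpolation on unit intervals then gives their rapid decay.

The left end is treated in the same way. ∎

The conclusion of item 2 is the decay hypothesis on which the direct problem in [6] is built. Here it is derived from a condition at $t=0$.

**Corollary 2.** *For every $v^{\rm in}\in W^{5,\infty}(\mathbb R;\mathbb C)$, the DNLS equation*

$$
iv_t+v_{xx}+i(|v|^2v)_x=0,\qquad v(\cdot,0)=v^{\rm in}, \tag{3.17}
$$

*has a unique global bounded classical solution.*

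*Proof.* Let $u$ solve (1.1) with $N=1$ and

$$
u^{\rm in}=v^{\rm in}\exp\Big(i\int_0^x|v^{\rm in}|^2dy\Big)\in W^{5,\infty}.
$$

Put $\varrho=|u|^2$ and $\mathcal J=-2\operatorname{Im}(u^*u_x)+\frac12\varrho^2$. Equation (1.1) gives

$$
\varrho_t=\mathcal J_x,\qquad iu_t+u_{xx}+\mathcal Ju=i\varrho u_x .
$$

Define $\vartheta$ by $\vartheta_x=\varrho$, $\vartheta_t=\mathcal J$ and $\vartheta(0,0)=0$. Then $v=ue^{-i\vartheta}$ satisfies

$$
iv_t+v_{xx}=e^{-i\vartheta}\big(-i\varrho u_x-i\varrho_xu-\varrho^2u\big)=-i(\varrho v)_x .
$$

It has the required initial value and bounds.

Conversely, a bounded classical solution of (3.17) satisfies $\varrho_t=\mathcal J_x$ with $\varrho=|v|^2$ and $\mathcal J=-2\operatorname{Im}(v^*v_x)-\frac32\varrho^2$. Reversing the computation shows that $ve^{i\vartheta}$ is a bounded classical solution of (1.1). Uniqueness follows from Theorem 2. ∎

## 4. Summary and discussion

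We have constructed the IST for the $N$-component GI equation for all initial data in $W^{5,\infty}$, and used it to prove global existence, uniqueness and persistence of boundary conditions. This settles, for such data, the nonparallel problem posed in [6]. The same RH problem covers unequal amplitudes, different wave numbers at the two ends, periodic and almost periodic data, eigenvalues of any multiplicity, and spectral singularities.

Two features of the equation make the construction work. First, the nonlinear term in the Riccati equation (2.5) perturbs the exponent $2i\zeta$ only by $O(|\zeta|^{-1})$. The Weyl function can therefore be controlled down to $|\operatorname{Im}\zeta|\sim|\zeta|^{-1}$, which is the scale on which $e^{ik^4t}$ stays bounded. Second, the vanishing argument needs positivity only on the real $k$-axis, so no smallness condition arises from the imaginary axis.

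The results have limitations. We require more smoothness than the $L^{1,1}$ condition used for the direct problem in [6]. At finite regularity the bound (3.11) loses three derivatives, so the low-regularity theorems [9–12] are not contained in ours. The constants come from compactness, and we obtain no growth rate in $T$. Data with higher-order poles are covered by the RH problem, but we do not derive closed formulas for the corresponding solitons. Such formulas, and the long-time asymptotics under nonparallel NZBCs, are natural next problems.
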